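# Optimal quantum hypothesis selection by exponential weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $M$ known quantum states and copies of an unknown state $\rho$, hypothesis selection asks for a candidate nearly as close to $\rho$ as the best one. We prove that $\Theta(\log(M/\delta)/\varepsilon^2)$ copies are necessary and sufficient, with the optimal approximation factor 3 and no dependence on the dimension. This is the classical rate. The best previous dimension-free bound was $O(\log M\,\log(M/\delta)/\varepsilon^2)$. The proof turns Audibert's analysis of sequential exponential weights into an operator inequality, and combines it with a new way to make the error of a gentle measurement exponentially small at a constant-factor cost in copies.

## 1. Introduction

Let $\sigma_1,\dots,\sigma_M$ be known states on $\mathbb C^d$, and let $d_{\rm tr}(\rho,\sigma)=\frac12\|\rho-\sigma\|_1$. From copies of an arbitrary unknown state $\rho$, we want to find an index $\hat\imath$ such that, with probability at least $1-\delta$,

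$$d_{\rm tr}(\rho,\sigma_{\hat\imath})\le 3\min_i d_{\rm tr}(\rho,\sigma_i)+\varepsilon. \tag{1}$$

For probability distributions, $O(\log(M/\delta)/\varepsilon^2)$ samples suffice, because all pairwise tests can be run on the same sample [Y, DL]. Quantum tests do not commute, so this argument fails.

Bădescu and O'Donnell [BO] posed the quantum problem. They singled out a dependence linear in $\log M$ as the goal, since it would let one learn any class of states at the rate given by its metric entropy.

### Previous results

| Source | Copies |
|---|---|
| Bădescu–O'Donnell [BO] (factor 3.01, constant $\delta$) | $\tilde O\big(\min\{\log^3M/\varepsilon^2,\ \log^2M\log d/\varepsilon^4\}\big)$ |
| Chen–O'Donnell–Pelecanos–Wright [COPW] (constant $\delta$) | $O(\log M\sqrt{\log d}/\varepsilon^3)$ |
| Jeronimo–Huang–Liu [JHL]; Grewal–Pelecanos–Spilecki–Tang–Wright [GPSTW] | $O(\log M\,\log(M/\delta)/\varepsilon^2)$ |

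The last two rows are shadow tomography bounds, which apply through the reduction in [BO]. The classical rate was known in special cases: well-separated hypotheses [BO], pure states (through classical shadows, see [Z+]), and $\varepsilon\lesssim1/d$ (see [PSTW, GPSTW]).

### New results

Throughout, $M\ge2$ and $\varepsilon,\delta\in(0,1/2]$. All implied constants are absolute.

**Theorem 1 (hypothesis selection).** There is a measurement on $O(\log(M/\delta)/\varepsilon^2)$ copies that achieves (1) with probability at least $1-\delta$, for every $\rho$.

This is optimal in $M$, $\varepsilon$ and $\delta$ jointly. The matching lower bound is classical and is recalled in Section 5. The factor 3 cannot be lowered by any selection rule with dimension-free sample complexity, even classically [BKM].

Theorem 1 follows from a more general statement.

**Theorem 2 (min–max selection).** Let $E_{ij}$, for $i,j\in[M]$, be Hermitian with $\|E_{ij}\|\le1$. Put $\ell_i=\max_j\operatorname{tr}(\rho E_{ij})$. There is a measurement on $O(\log(M/\delta)/\varepsilon^2)$ copies that, for every $\rho$, outputs $\hat\imath$ with $\ell_{\hat\imath}\le\min_i\ell_i+\varepsilon$ with probability at least $1-\delta$.

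When $E_{ij}$ does not depend on $j$, this gives offline threshold search at the optimal rate. In that special case the rate for constant $\delta$ is implicit in [COPW], and the new part is the additive $\log(1/\delta)$.

We also obtain a quantum version of the Le Cam–Birgé theorem [LC, Bi]. Let $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$. The purified distance $d_P=\sqrt{1-F^2}$ is a metric.

**Theorem 3 (fast rates).** Let $\mathcal C$ be a set of states and $D\ge1$. Suppose that for every $r\ge\varepsilon/64$, each $d_P$-ball of radius $r$ in $\mathcal C$ is covered by at most $e^D$ balls of radius $r/2$ centred in $\mathcal C$. Then $O((D+\log(1/\delta))/\varepsilon^2)$ copies of any $\rho$ suffice to output $\hat\sigma\in\mathcal C$ such that, with probability at least $1-\delta$,

$$d_P(\rho,\hat\sigma)\le513\inf_{\sigma\in\mathcal C}d_P(\rho,\sigma)+\varepsilon .$$

For $M$ hypotheses and $n$ copies, the infidelity of the output is therefore at most a constant times the best infidelity, plus $O(\log(M/\delta)/n)$.

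These results concern the number of copies only. The measurements are collective, we make no claim about running time, and the constants are not optimized. We do not settle shadow tomography, which asks for all the expectation values at once.

### Method and credit

Audibert [A] analyses a predictor that draws from Gibbs weights at a uniformly random time. His "variance inequality" bounds the loss of one draw by the drop in a log-partition function, plus a second-order term. The drops telescope, by Barron's chain rule. His key point is to apply inequalities under the Gibbs distribution rather than under the law of the data, so that they can hold for every data sequence.

The quantum counterpart of "for every data sequence" is an operator inequality (Lemma 6). It holds on entangled inputs, and our amplification step depends on this.

Section 3 uses this inequality to build a measurement that disturbs each copy only slightly. That measurement errs, up to an exponentially small probability, only when it has disturbed many copies. Section 4 shows how to condition on this not happening.

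We also borrow the following tools:

- the resolvent form of the pretty good measurement, which comes from recovery maps [J+] and is used in [JHL];
- the stability of exponential weights, as in differential privacy [MT];
- Pickl's excitation count [P], brought to this area by [COPW];
- Combes–Thomas weighted norms [CT];
- Renner's treatment of almost symmetric states [R].

## 2. The gap problem

Write $\theta_{ij}=\operatorname{tr}(\rho E_{ij})$. In the *gap problem*, the answer is an index $i\in[M]$ or the symbol $\varnothing$.

- The answer $i$ is *wrong* if $\ell_i>1/2$.
- The answer $\varnothing$ is *wrong* if $\min_i\ell_i<-1/2$.

**Proposition 4.** There is a measurement on $O(\log(M/\delta))$ copies whose answer is wrong with probability at most $\delta$, for every $\rho$.

**Reduction to pure states.** We use the random purification channel [TWZ, GML], whose construction is short. Let $\Omega_U=\sum_a e_a\otimes Ue_a$ with $U$ Haar-random, and let $\Xi=\mathbb E\,(|\Omega_U\rangle\langle\Omega_U|)^{\otimes n}$.

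The partial trace of $\Xi$ over the second factors is $I$, so $X\mapsto \Xi^{1/2}(X\otimes I)\Xi^{1/2}$ is a channel. The operator $\Xi$ commutes with $Y^{\otimes n}\otimes I$ for every unitary $Y$, and hence for every matrix $Y$. So the channel maps $\rho^{\otimes n}$ to $\mathbb E\,(|\psi_U\rangle\langle\psi_U|)^{\otimes n}$, where $\psi_U=(\sqrt\rho\otimes I)\Omega_U$ purifies $\rho$.

After replacing $E_{ij}$ by $E_{ij}\otimes I$, it suffices to prove Proposition 4 for a pure state $\psi$ in a finite-dimensional space $\mathcal H$.

**Notation.** An operator $X$ acting on copy $c$ is written $X^{(c)}$. Operators are extended by the identity to other registers. A vector is *symmetric* if every permutation of the copies fixes it.

Let $Q=I-|\psi\rangle\langle\psi|$. The operator $\mathsf N_S=\sum_{c\in S}Q^{(c)}$ counts the *excited* copies in a set $S$. It is used only in the analysis.

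An *instrument* is a contraction $V:\mathcal H^{\otimes k}\to\mathcal K\otimes\mathcal H^{\otimes k}$. We call $\mathcal K$ the *record* and the output copies the *slots*.

The swap test on registers $c,c'$ has passing projector $P_{cc'}=(I+\mathrm{SWAP}_{cc'})/2$. We call $V$ *$\alpha$-gentle* if

$$\|P_{c,k+1}(V\otimes I)v\|^2\ge1-\alpha$$

for every $c\in[k]$ and every symmetric unit vector $v\in\mathcal H^{\otimes(k+1)}$.

## 3. Exponential weights as an instrument

Fix $0<\eta\le1/100$ and an integer $m$ with $\log(M+1)\le\eta^2m$. Put $\beta=e^{-\eta^2m}$, and add dummy observables $E_{i0}=0$. For a set $S$ of copies, define

$$W_{ij}=\exp\Big(\eta\sum_{c\in S}E_{ij}^{(c)}\Big),\qquad Z_i=\sum_{j=0}^MW_{ij},\qquad T_i=Z_i^{-1},\qquad \Lambda=\beta I+\sum_{i=1}^MT_i .$$

Thus $Z_i$ is a soft maximum over $j$, and $T_i$ is the Gibbs weight of $i$. Since $Z_i\succeq I$, we have $\beta I\preceq\Lambda\preceq(M+1)I$.

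The outcomes $a$ are the pairs $(i,j)$, which give the answer $i$, and the symbol $\varnothing$. Put

$$B_{ij}=W_{ij}^{1/2}T_i,\qquad B_\varnothing=\beta^{1/2}I,\qquad R_s=(\Lambda+s)^{-1}\quad(s>0).$$

Let $B$ be the column of all the $B_a$. Then $B^*B=\Lambda$ and $\int_0^\infty R_s\Lambda R_s\,ds=I$. Hence

$$U_S:\ v\longmapsto (B_aR_sv)_{a,s}$$

is an isometry, where the norm on the right is $\ell^2$ in $a$ and $L^2$ in $s$. The outcome $a$ has POVM element $N_a=\int_0^\infty R_sB_a^*B_aR_s\,ds$.

The components of $x=U_Sv$ satisfy

$$x_{ij}=W_{ij}^{1/2}W_{il}^{-1/2}x_{il}\qquad\text{for all }i,j,l. \tag{2}$$

In the next two lemmas $c\notin S$, and primes refer to the set $S'=S\cup\{c\}$.

**Lemma 5 (stability).** $\|U_{S'}-U_S\|\le6\eta$.

*Proof.* Put $\xi=e^\eta-1$. We have $e^{-\eta}W_{ij}\preceq W'_{ij}\preceq e^\eta W_{ij}$. The same two-sided bound follows for $Z_i$, $T_i$ and $\Lambda$. Therefore

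$$\|T_i^{-1/2}(T_i'-T_i)T_i^{-1/2}\|\le\xi,\qquad\|\Lambda^{-1/2}(\Lambda'-\Lambda)\Lambda^{-1/2}\|\le\xi,$$

and $\|By\|\le2\|B'y\|$ for every $y$.

Next,

$$B'_{ij}-B_{ij}=\big(I-e^{-\eta E_{ij}^{(c)}/2}\big)B'_{ij}+W_{ij}^{1/2}(T_i'-T_i).$$

Since $\sum_j\|W_{ij}^{1/2}z\|^2=\|T_i^{-1/2}z\|^2$ for every $z$, this gives

$$\|(B'-B)y\|\le\xi\|B'y\|+\xi\|By\|\le3\xi\|B'y\|.$$

Finally,

$$B'R'_s-BR_s=(B'-B)R_s'+BR_s(\Lambda-\Lambda')R'_s,$$

and $\|BR_s\Lambda^{1/2}\|\le1$. So $\|(B'R'_s-BR_s)v\|\le5\xi\|B'R_s'v\|$. Square, integrate over $s$, and use $5\xi\le6\eta$. ∎

**Lemma 6 (operator variance inequality).**

$$\eta\sum_{i,j}N_{ij}E_{ij}^{(c)}\ \preceq\ \log\Lambda-\log\Lambda'+2\eta^2I .$$

*Proof.* Let $D_i=\sum_jW_{ij}E_{ij}^{(c)}$. Then $-Z_i\preceq D_i\preceq Z_i$ and $Z'_i\succeq Z_i+\eta D_i$. Inversion reverses the operator order, and $(1+x)^{-1}\le1-x+2\eta^2$ for $|x|\le\eta$. Hence

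$$T_i'\preceq T_i-\eta T_iD_iT_i+2\eta^2T_i .$$

Summing over $i$ gives

$$X:=\Lambda'-\Lambda\preceq-\eta\sum_{i,j}B_{ij}^*B_{ij}E_{ij}^{(c)}+2\eta^2\Lambda .$$

The resolvent identity gives $R_s-R'_s=R_sXR_s-R_sXR'_sXR_s\preceq R_sXR_s$. Therefore

$$\log\Lambda'-\log\Lambda=\int_0^\infty(R_s-R'_s)\,ds\preceq-\eta\sum_{i,j}N_{ij}E_{ij}^{(c)}+2\eta^2I.\qquad∎$$

**The instrument $V$.** It acts on $k=3m$ copies.

1. Choose $t$ uniformly from $\{m,\dots,2m-1\}$ and apply $U_{[t]}$. Keep $(t,a,s)$ in the record. Call the resulting isometry $U$.
2. If $a=(i,j)$, apply the spectral projector
$$G_{ij}=\mathbf 1\Big(\frac1m\sum_{c=2m+1}^{3m}E_{ij}^{(c)}\le\frac18\Big).$$
If $a=\varnothing$, do nothing. Call this controlled projector $G$.

Set $V=GU$.

**Lemma 7.** $V$ is $24\eta^{1/4}$-gentle.

*Proof.* Let $v$ be a symmetric unit vector on $3m+1$ copies. Fix $t$, let $x=U_{[t]}v$, and write $\langle X\rangle=\langle x,Xx\rangle$.

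For a transposition $\pi$ of the copies, $\pi x=U_{\pi[t]}v$. So Lemma 5 gives

$$\|\pi x-x\|\le12\eta. \tag{3}$$

Let $E^{(c)}$ act as $E_{ij}^{(c)}$ on outcome $(i,j)$ and as $0$ on outcome $\varnothing$. These operators commute. Let $A$ be their average over $c\le t$, and $A'$ their average over $2m<c\le3m$. Subscripts $\pm$ denote positive and negative parts. We make three estimates.

*The mean of $A'$.* By the symmetry of $v$,

$$\langle A'\rangle=\Big\langle v,\sum_{i,j} N_{ij}E_{ij}^{(t+1)}v\Big\rangle.$$

Apply Lemma 6 and average over $t$. The logarithms telescope, so

$$\mathbb E_t\langle A'\rangle\le\frac{\log(M+1)-\log\beta}{\eta m}+2\eta\le4\eta .$$

*The negative part of $A$.* By (2) with $l=0$,

$$\langle e^{-\eta tA}\rangle=\|x_\varnothing\|^2+(M+1)\sum_i\|x_{i0}\|^2\le M+1 .$$

Jensen's inequality gives $\langle A_-\rangle\le\log(M+2)/(\eta t)\le2\eta$.

*The difference $A-A'$.* By (3), every $\langle E^{(c)}E^{(c')}\rangle$ with $c\ne c'$ is within $48\eta$ of $\langle E^{(1)}E^{(2)}\rangle$. Write $A-A'=\sum_c\lambda_cE^{(c)}$. Then $\sum\lambda_c=0$, $\sum|\lambda_c|=2$ and $\sum\lambda_c^2\le2/m$. Hence

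$$\langle(A-A')^2\rangle\le192\eta+4/m\le196\eta.$$

Since $A'_+\preceq A'+A_-+|A-A'|$, the three estimates give $\mathbb E_t\langle A'_+\rangle\le15\sqrt\eta$. By Markov's inequality, $\|(I-G)Uv\|^2\le120\sqrt\eta$.

Also $\|(I-P_{c,k+1})Uv\|\le6\eta$ by (3). So $\|P_{c,k+1}GUv\|\ge1-12\eta^{1/4}$, which proves the lemma. ∎

From now on let $\gamma=10^{-5}$, $\Pi_S=\mathbf 1(\mathsf N_S\le\gamma k)$ and $\Pi=\Pi_{[k]}$. Note that $\Pi\preceq\Pi_S$ for every $S\subseteq[k]$. Let $\mathsf W$ be the projector on the record onto the answers that are wrong for $\psi$.

**Lemma 8.** $\|(\mathsf W\otimes\Pi)V\|^2\le4e^{-\eta^2m}$.

This is an operator norm bound, so it holds for every input.

*Proof.* We first prove a moment bound. Suppose $0\preceq Y\preceq I+\eta H$, where $\|H\|\le3$ and $\langle\psi,H\psi\rangle\le-1/10$. Bounding the off-diagonal blocks of $H$ with $6ab\le a^2/20+180b^2$ gives $H\preceq-I/20+184Q$. So for $|S|\ge m$,

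$$Y^{\otimes S}\preceq\exp\big(\eta(-|S|/20+184\,\mathsf N_S)\big),\qquad\text{and hence}\qquad\|\Pi_SY^{\otimes S}\Pi_S\|\le e^{-\eta m/40}. \tag{4}$$

Fix $t$ and any unit input $v$, and let $x=U_{[t]}v$. There are three kinds of wrong outcome.

*(a) The outcome $\varnothing$.* Some $i$ has $\theta_{ij}<-1/2$ for all $j\ge1$. Apply (4) with $Y=e^{\eta E_{ij}}$ and $H=E_{ij}+\eta I$. This gives $\|\Pi Z_i\Pi\|\le1+Me^{-\eta m/40}\le2$. Since $T_i\preceq\Lambda$,

$$\|\Pi x_\varnothing\|^2=\beta\int_0^\infty\|\Pi Z_i^{1/2}T_i^{1/2}R_sv\|^2\,ds\le2\beta .$$

*(b) An outcome $(i,j)$ with $\theta_{ij}\ge1/4$.* On the last $m$ copies, $G_{ij}\preceq Y^{\otimes m}$ with $Y=e^{\eta(I/8-E_{ij})}$. Apply (4) with $H=(1/8+2\eta)I-E_{ij}$. This gives

$$\|\Pi G_{ij}x_{ij}\|^2\le e^{-\eta m/40}\|x_{ij}\|^2.$$

*(c) An outcome $(i,j)$ with $\theta_{ij}<1/4$ and $\ell_i>1/2$.* Choose $l=l(i)$ with $\theta_{il}>1/2$. Apply (4) with

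$$Y=e^{\eta E_{ij}/2}e^{-\eta E_{il}}e^{\eta E_{ij}/2},\qquad H=E_{ij}-E_{il}+3\eta I .$$

The projector $\Pi_{[t]}$ commutes with $G_{ij}$. So (2) gives

$$\|\Pi G_{ij}x_{ij}\|^2\le\|\Pi_{[t]}W_{ij}^{1/2}W_{il}^{-1/2}\|^2\,\|x_{il}\|^2\le e^{-\eta m/40}\|x_{il}\|^2 .$$

Summing over the wrong outcomes gives at most $2\beta+(M+2)e^{-\eta m/40}\le4e^{-\eta^2m}$. ∎

## 4. Amplifying a gentle instrument

We would like to condition on the event $\Pi$, but it depends on the unknown state. The next theorem achieves the same effect with twice as many copies. It applies to any gentle instrument.

**Theorem 9.** For each $\gamma\in(0,1)$ there are $\alpha,c_0>0$ and $k_0$, depending only on $\gamma$, with the following property. Let $V$ be an $\alpha$-gentle instrument on $k\ge k_0$ copies, and fix a projective measurement on its record. Then there is a measurement on $2k$ copies, with the same outcomes, such that

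$$\Pr_{\psi^{\otimes2k}}[\text{outcome}\in\mathcal W]\le2\,\|(\mathsf W\otimes\Pi)V\|^2+2e^{-c_0k}$$

for every unit vector $\psi$ and every set $\mathcal W$ of outcomes. Here $\mathsf W$ is the projector of $\mathcal W$, and $\Pi=\mathbf 1(\mathsf N_{[k]}\le\gamma k)$.

The idea is to swap-test some slots against fresh copies, keep the branch in which few tests fail, and renormalize this map into an isometry. The renormalization itself disturbs the input. The next lemma shows that the probability of a large disturbance is far smaller than the failure probability we started from. So the step can be iterated.

### 4.1 Renormalization nearly preserves symmetry

**Lemma 10.** Let $1\le b\le t$ be integers, $n=t+2b$, $\kappa=b/n$ and $2\le L\le n$. Let $X$ be an operator on $t$ copies that commutes with permutations and satisfies $0\preceq X\preceq e^{-L}I$. Let $\bar X$ be its average over the $t$-subsets of $[t+b]$. Let $v$ be a symmetric unit vector on $n$ copies. Then for every integer $\Delta\ge0$,

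$$(I-\bar X)^{-1/2}v=\sum_{S\subseteq[n],\ |S|\le\Delta}u_S+u_{\rm err},$$

where each $u_S$ is fixed by all permutations of $[n]\setminus S$, and

$$\|u_S\|\le2\kappa^{-\Delta/2},\qquad\|u_{\rm err}\|\le2\sqrt{n+1}\,\exp\Big(-\frac\Delta8\sqrt{L/n}\Big).$$

*Proof.* We replace the set $[t+b]$ by a random set $J$, and show that the resulting vector is nearly a low-degree function of $J$.

**Random labels.** Give each copy an independent label $1$, $2$ or $3$, with probabilities $1-2\kappa$, $\kappa$, $\kappa$. Let $T$ be the set of copies with label 1, and $J$ the set with label 1 or 2. Let $X_T$ be the average of $X$ over the $t$-subsets of $T$, with $X_T=0$ if $|T|<t$.

Given $|J|=t+b$, the size $|T|$ is binomial with integer mean $t$, which is therefore a median. So

$$p:=\Pr\big[|T|\ge t\ \big|\ |J|=t+b\big]\ge1/2.$$

Define $\Phi(J)=p^{-1}\,\mathbb E[X_T\mid J]$. Then $\Phi([t+b])=\bar X$.

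We work in the $L^2$ space of $\mathcal H^{\otimes n}$-valued functions of the labels. Let $\chi$ be the indicator of label 3, standardized to mean 0 and variance 1. Then $|\chi|\le\kappa^{-1/2}$.

Every function of $J$ has an orthogonal expansion $f=\sum_S\chi_S\hat f_S$, where $\chi_S$ is the product of $\chi$ over the copies in $S$. Let $\mathsf D$ be the operator that multiplies the $S$-term by $|S|$.

**A weighted norm bound.** For $z>0$, define an operator $\Gamma_z$ on functions of one label. It fixes the functions that are constant on $\{2,3\}$, and multiplies their orthogonal complement by $z$. It commutes with multiplication by the indicator of label 1. Hence $\Gamma_z^{\otimes n}$ commutes with multiplication by $X_T$.

The component of $\chi$ in that orthogonal complement has squared norm

$$q=\frac{\kappa/2}{\kappa(1-\kappa)}\in[1/2,3/4].$$

So the compression of $\Gamma_z$ to $\operatorname{span}\{1,\chi\}$ is $\operatorname{diag}(1,\,1-q+qz)$. For a function $f$ of $J$, it follows that

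$$\|(\Gamma_z^{1/2})^{\otimes n}f\|=\|(1-q+qz)^{\mathsf D/2}f\| .$$

Put $\tau=\sqrt{L/n}\le1$ and $a_\pm=1-q+qe^{\pm\tau}$. For functions $f,g$ of $J$,

$$|\langle f,\Phi g\rangle|=p^{-1}\Big|\big\langle(\Gamma_{e^{-\tau}}^{1/2})^{\otimes n}f,\ X_T\,(\Gamma_{e^{\tau}}^{1/2})^{\otimes n}g\big\rangle\Big|\le2e^{-L}\,\|a_-^{\mathsf D/2}f\|\,\|a_+^{\mathsf D/2}g\| .$$

We have $a_-\le e^{-\tau/4}$, and

$$1\le a_-a_+=1+q(1-q)(2\cosh\tau-2)\le e^{\tau^2/2}.$$

With the weight $w=a_-^{-\mathsf D/2}$, we conclude that

$$\|w\Phi w^{-1}\|\le2e^{-L}(a_-a_+)^{n/2}\le2e^{-3L/4}\le1/2 .$$

**Truncation.** Let $h(J)=(I-\Phi(J))^{-1/2}v$. The weight $w$ fixes the constant function $v$, so the binomial series gives $\|wh\|\le2$. In particular $\|\hat h_S\|\le2$ for every $S$. The part $h_{>\Delta}$ of degree above $\Delta$ has $L^2$ norm at most $2e^{-\tau\Delta/8}$.

Since $v$ is symmetric, $h(\pi J)=\pi h(J)$ for every permutation $\pi$. This has two consequences. First, $\hat h_S$ is fixed by all permutations of $[n]\setminus S$. Second, $\|h_{>\Delta}(J)\|$ depends only on $|J|$.

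The size $|J|$ is binomial with integer mean $t+b$, which is therefore its mode. So $\Pr[|J|=t+b]\ge1/(n+1)$. The lemma follows with $u_S=\chi_S([t+b])\,\hat h_S$ and $u_{\rm err}=h_{>\Delta}([t+b])$. ∎

### 4.2 Proof of Theorem 9

Let $V_0$ be $V$ followed by a uniformly random permutation of the slots, which is stored in the record. Then $V_0$ is still $\alpha$-gentle, and $\|(\mathsf W\otimes\Pi)V_0\|=\|(\mathsf W\otimes\Pi)V\|$.

We construct contractions $V_r$ that take $n_r$ copies to a record and some remaining slots, starting from $n_0=k$. Each $V_r$ will have *exchangeable slots*. This means that for every input, possibly entangled with other registers, the output with the record traced out is invariant under permutations of the slots.

Call $V_r$ *$(b,\lambda,L)$-good* if the following holds for every symmetric unit vector on $n_r+b$ copies. Apply $V_r$ to the first $n_r$ copies, and swap-test its last $b$ slots against the other $b$ copies, in pairs. Then the branch in which at most $\lambda b$ tests fail has squared norm at least $1-e^{-L}$.

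**Parameters.** Put

$$y_0=(2/k)^{1/16},\qquad y_{r+1}=y_r^{13/16},$$

$$b_r=\lceil y_rk\rceil,\qquad L_r=y_r^{16}k,\qquad\lambda_r=\frac\gamma{32}+\sum_{l<r}y_l .$$

Choose $y_*>0$ sufficiently small in terms of $\gamma$, and then $k_0$ sufficiently large. Let $R\ge1$ be the first index with $y_R>y_*$.

For $r<R$ we have $y_{r+1}\ge2y_r$, so $\sum_{r\le R}y_r\le2y_*^{13/16}$. We may therefore assume

$$\sum_{r\le R}b_r\le\frac{\gamma k}4,\qquad\lambda_R\le\frac\gamma{16},\qquad\prod_{r<R}(1-e^{-L_r})^{-1}\le2. \tag{5}$$

We show by induction that $V_r$ is $(b_r,\lambda_r,L_r)$-good for all $r\le R$.

**Base case.** Count the norm lost by $V_0$ as a failure of every test. By gentleness, each test then fails with probability at most $\alpha$. Take $\alpha=e^{-2}\gamma/32$. Markov's inequality gives the claim, since $L_0=2$.

**Construction of $V_{r+1}$.** Let $t=n_r+b_r$ and $n_{r+1}=t+b_{r+1}$.

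Let $Y$ be the contraction on $t$ copies that applies $V_r$ and then projects onto the event that at most $\lambda_rb_r$ of the $b_r$ swap tests fail. The tested registers are moved into the record. Writing $\Sigma_t$ for the projector onto the symmetric subspace of $t$ copies, put

$$X=\Sigma_t(I-Y^*Y)\Sigma_t .$$

By the induction hypothesis, $0\preceq X\preceq e^{-L_r}I$. Let $\bar X$ be the average of $X$ over the $t$-subsets of $[n_{r+1}]$, and define

$$V_{r+1}=(Y\otimes I)\,(I-\bar X)^{-1/2}\,\Sigma_{n_{r+1}} .$$

The input copies not used by $Y$ also go into the record.

For symmetric $u$ we have $\|(Y\otimes I)u\|^2=\langle u,(I-\bar X)u\rangle$. Also, $\bar X$ preserves the symmetric subspace. So $V_{r+1}$ is an isometry on that subspace. Its remaining slots are exchangeable, because the new operations act neither on them nor on the record of $V_r$.

Let $\Theta$ be any projector acting on the original record and on slots that are never tested in the construction. It commutes with the tests, so

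$$\|\Theta V_{r+1}\|^2\le(1-e^{-L_r})^{-1}\|\Theta V_r\|^2. \tag{6}$$

**Inductive step.** Write $y=y_r$. Let $v$ be a symmetric unit vector on $n=n_{r+1}+b_{r+1}$ copies. By (5), $n\le2k$. Put $u=(I-\bar X)^{-1/2}v$.

There are $b_r$ *old* tests inside $Y$, and $b_{r+1}\ge b_r$ *new* tests. They act on disjoint pairs of registers. Let $\mathsf M$ be the projector onto the event that the failure frequency of the new tests exceeds that of the old tests by more than $y$.

The map $V_{r+1}$ loses no norm on $v$. In its output, the old failure frequency is at most $\lambda_r$. Since $\lambda_{r+1}=\lambda_r+y$, it suffices to prove

$$\|\mathsf M\,(V_r\otimes I)u\|\le e^{-L_{r+1}/2}=e^{-y^{13}k/2}. \tag{7}$$

Decompose $u$ by Lemma 10, with $b=b_{r+1}$, $L=L_r$ and $\Delta=\lfloor y^4k\rfloor$. Here $\Delta\ge y^4k/2$ and $\kappa\ge y/2$.

Fix $S$, and consider the test outcomes in the vector $(V_r\otimes I)u_S$. Discard the tests whose fresh copy lies in $S$. This changes each of the two frequencies by at most $\Delta/b_r\le y/4$, and leaves at least $b_r/2$ tests in each group.

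The remaining outcomes are exchangeable. Indeed, the slots are exchangeable, and $u_S$ is fixed by permutations of the remaining fresh copies.

On the event $\mathsf M$, the two remaining frequencies differ by more than $y/2$. So either the new frequency exceeds the pooled frequency by more than $y/4$, or the old one falls below it by more than $y/4$. Condition on the total number of failures and apply Hoeffding's inequality for sampling without replacement [H]. This gives

$$\|\mathsf M(V_r\otimes I)u_S\|^2\le2e^{-y^3k/16}\,\|u_S\|^2 .$$

There are at most $(en/\Delta)^\Delta$ sets $S$. By the triangle inequality, the left side of (7) is at most

$$3\exp\Big(Cy^4k\log\frac1y-\frac{y^3k}{32}\Big)+2\sqrt{2k+1}\,\exp\Big(-\frac{y^{12}k}{23}\Big)$$

for an absolute constant $C$.

If $y_*$ is small enough, both exponents are at most $-y^{13}k$. Moreover $y^{13}k\ge k^{3/16}$, so the prefactors sum to at most $e^{y^{13}k/2}$ when $k\ge k_0$. This proves (7) and completes the induction.

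**The measurement.** Apply $V_R$ to $n_R\le2k$ copies and measure the original record. On the orthogonal complement of the symmetric subspace, complete the measurement arbitrarily.

Let the input be $\psi^{\otimes n_R}$, and let $\mathsf N'$ count the excitations among the remaining slots. For the analysis, imagine swap-testing $b_R$ of these slots against further copies of $\psi$.

Against $\psi$, the failure operator of a swap test is $Q/2$. So the tests can be simulated by measuring $Q$ on every slot, and letting each excited tested slot fail with probability $1/2$.

Condition on any value $\mathsf N'>\gamma k/2$. By exchangeability, the number of failures has mean at least $\gamma b_R/4$ and variance at most $b_R$. For large $k$, Chebyshev's inequality shows that it exceeds $\gamma b_R/16\ge\lambda_Rb_R$ with probability at least $1/2$. Since $V_R$ is $(b_R,\lambda_R,L_R)$-good,

$$\Pr[\mathsf N'>\gamma k/2]\le2e^{-L_R}\le2e^{-y_*^{16}k}.$$

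Finally, take $\Theta=\mathsf W\otimes\mathbf 1(\mathsf N'\le\gamma k/2)$. At most $\gamma k/4$ slots were used up, so $\Theta\preceq\mathsf W\otimes\Pi$ on the output of $V_0$. By (5) and (6),

$$\Pr[\text{outcome}\in\mathcal W,\ \mathsf N'\le\gamma k/2]\le\|\Theta V_R\|^2\le2\,\|(\mathsf W\otimes\Pi)V\|^2 .$$

Adding the last two displays proves Theorem 9, with $c_0=y_*^{16}$. ∎

**Proof of Proposition 4.** Take $\gamma=10^{-5}$, and let $\alpha,c_0,k_0$ be given by Theorem 9. Fix an absolute constant $\eta\le1/100$ with $24\eta^{1/4}\le\alpha$. Let $m\ge\max\{k_0,\ \eta^{-2}\log(M+1)\}$.

By Lemmas 7 and 8 and Theorem 9, there is a measurement on $6m$ copies whose answer is wrong with probability at most $8e^{-\eta^2m}+2e^{-3c_0m}$. So $m=O(\log(M/\delta))$ suffices. ∎

## 5. Proofs of the main theorems

### Proof of Theorem 2

We maintain an interval $[a,a+w]$ and an index $\hat\imath$ such that

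$$a\le\min_i\ell_i\qquad\text{and}\qquad\ell_{\hat\imath}\le a+w.$$

Start with $[-1,1]$ and any index.

In one round, let $z=a+w/2$. Group the copies into blocks of size $b=\lceil64/w^2\rceil$, and define the block observables

$$\tilde E_{ij}=\operatorname{sign}\Big(\frac1b\sum_{c=1}^bE_{ij}^{(c)}-z\Big).$$

By Hoeffding's inequality, the expectation of $\tilde E_{ij}$ in $\rho^{\otimes b}$ is above $1/2$ if $\theta_{ij}\ge z+w/4$. It is below $-1/2$ if $\theta_{ij}\le z-w/4$.

Apply Proposition 4 to the $\tilde E_{ij}$ on fresh blocks, and suppose that its answer is not wrong.

- If the answer is $i$, then $\ell_i\le z+w/4$. Set $\hat\imath=i$ and lower the right endpoint to $z+w/4$.
- If the answer is $\varnothing$, then $\min_i\ell_i\ge z-w/4$. Raise the left endpoint to $z-w/4$.

After $r$ rounds the width is $w_r=2(3/4)^r$. Stop at the first $K$ with $w_K\le\varepsilon$.

Give round $r\in\{0,\dots,K-1\}$ the failure probability $\delta2^{-(K-r)}$. These sum to less than $\delta$. The total number of copies is

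$$\sum_{r<K}O\big(w_r^{-2}(\log(M/\delta)+K-r)\big)=O\big(\log(M/\delta)/\varepsilon^2\big).\qquad∎$$

### Proof of Theorem 1

We use the classical minimum-distance argument [Y, DL].

For $i<j$, let $H_{ij}$ be the projector onto the positive eigenspace of $\sigma_i-\sigma_j$, and let $H_{ji}=I-H_{ij}$. Let $H_{ii}=0$. Take $E_{ij}=\operatorname{tr}(H_{ij}\sigma_i)I-H_{ij}$.

Then $\theta_{ij}=\operatorname{tr}\big(H_{ij}(\sigma_i-\rho)\big)$. It follows that

$$\ell_i\le d_{\rm tr}(\rho,\sigma_i),\qquad\theta_{ij}+\theta_{ji}=d_{\rm tr}(\sigma_i,\sigma_j).$$

Let $\sigma_{i^*}$ be a closest hypothesis, at distance $\zeta$ from $\rho$. With probability at least $1-\delta$, Theorem 2 gives $\ell_{\hat\imath}\le\zeta+\varepsilon$. In that case

$$d_{\rm tr}(\rho,\sigma_{\hat\imath})\le\zeta+d_{\rm tr}(\sigma_{i^*},\sigma_{\hat\imath})\le\zeta+\ell_{i^*}+\ell_{\hat\imath}\le3\zeta+\varepsilon.\qquad∎$$

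**The matching lower bound** is standard. Let $\varepsilon\le1/20$ and $\delta\le1/8$. Take $M$ words $s\in\{\pm1\}^N$ with pairwise Hamming distance at least $N/4$. To each word associate the diagonal state with the $2N$ entries $(1\pm9\varepsilon s_l)/(2N)$.

These states have pairwise trace distance above $2\varepsilon$ and pairwise relative entropy $O(\varepsilon^2)$. When $\rho$ is one of them, (1) forces exact identification. Fano's inequality and the two-point bound [T, Chapter 2] then require $\Omega(\log(M/\delta)/\varepsilon^2)$ copies.

### Proof of Theorem 3

We use the multiplicativity of $F$ under tensor products, and the Fuchs–van de Graaf inequalities $1-F\le d_{\rm tr}\le d_P$.

Let $r_l=2^{-l}$, and let $K$ be the first index with $r_K\le\varepsilon$. Start from any $\omega_0\in\mathcal C$. For $l=0,\dots,K-1$, do the following.

1. Take an $(r_l/128)$-cover $\mathcal N_l\subseteq\mathcal C$ of the ball of radius $r_l$ around $\omega_l$ in $\mathcal C$. By assumption we may take $|\mathcal N_l|\le e^{7D}$, with all its points within $(1+1/128)r_l$ of $\omega_l$.
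2. Let $b=\lceil8/r_l^2\rceil\le9/r_l^2$. Apply Theorem 1 to $\rho^{\otimes b}$ and the hypotheses $\{\sigma^{\otimes b}:\sigma\in\mathcal N_l\}$, with accuracy $1/10$ and failure probability $\delta2^{-(K-l)}$. Call the selected state $\omega_{l+1}$.

Output $\omega_K$. The number of copies is

$$\sum_{l<K}O\big(r_l^{-2}(D+\log(1/\delta)+K-l)\big)=O\big((D+\log(1/\delta))/\varepsilon^2\big).$$

Suppose that every call succeeds. Fix any $\sigma^*\in\mathcal C$, and put $\zeta=d_P(\rho,\sigma^*)$.

*Claim.* If $d_P(\omega_l,\sigma^*)\le r_l$ and $\zeta\le r_l/128$, then $d_P(\omega_{l+1},\sigma^*)\le r_{l+1}$.

To see this, note that some $\sigma\in\mathcal N_l$ has $d_P(\rho,\sigma)\le r_l/64$. For that $\sigma$,

$$d_{\rm tr}(\rho^{\otimes b},\sigma^{\otimes b})\le\sqrt b\,d_P(\rho,\sigma)\le3/64.$$

So $d_{\rm tr}(\rho^{\otimes b},\omega_{l+1}^{\otimes b})\le9/64+1/10<1/4$, and therefore $F(\rho,\omega_{l+1})^b\ge3/4$. Since $F\le e^{-d_P^2/2}$, this gives $d_P(\rho,\omega_{l+1})\le0.27\,r_l$. Adding $\zeta$ proves the claim.

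The bound $d_P(\omega_0,\sigma^*)\le r_0=1$ always holds. If $\zeta\le r_l/128$ for all $l<K$, the claim gives $d_P(\rho,\omega_K)\le\zeta+\varepsilon$.

Otherwise, let $l$ be the first index with $\zeta>r_l/128$. Then $d_P(\omega_l,\sigma^*)\le r_l$, and the later steps move the estimate by at most $3r_l$ in total. Hence $d_P(\rho,\omega_K)\le\zeta+4r_l\le513\zeta$.

Taking the infimum over $\sigma^*$ completes the proof. ∎
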